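\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\epsilon}
\newcommand{\vph}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE\bf Entropy of square-triangle random tilings\\[1ex] by Coordinate Bethe Ansatz}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that random tilings by squares and equilateral triangles with twelvefold symmetric tile frequencies have entropy per vertex $\log 108-2\sqrt3\log(2+\sqrt3)$. This value was obtained by Widom and Kalugin in 1993--94 under hypotheses on the Bethe roots.

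The transfer matrix acts on a periodic three-state chain. Using the coordinate Bethe ansatz, we express its largest eigenvalue, at finite size and in every sector containing all three states, through the unique positive solution of a $Q$-system on a hook. We deduce that the free energy exists at all positive densities and is given by a convex variational problem. We solve this problem explicitly at the twelvefold point.
\end{abstract}

\section{Introduction}

The coordinate Bethe ansatz (CBA) \cite{Bethe} looks for eigenvectors in the form of superposed plane waves. For three-state chains, Cramp\'e, Frappat and Ragoucy \cite{CFR} turned it into a systematic test. Collisions of two particles fix the amplitudes, including that of a doubly occupied site. Larger clusters then give constraints, and the solutions of these constraints are families of models with free parameters.

A well-known prediction of the CBA concerns another three-state system, the random tilings of the plane by squares and equilateral triangles. They are the basic model of twelvefold quasicrystals \cite{Kaw,OH}. They are also the puzzles that count Littlewood--Richardson coefficients \cite{KTW,Pur,ZJ}. Widom \cite{Wid} found the Bethe equations of their transfer matrix and solved them numerically. Kalugin \cite{Kal} then derived the entropy per vertex of the twelvefold phase,
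\begin{equation}\label{eq:sigma}
\sigma=\log 108-2\sqrt3\,\log(2+\sqrt3)=0.120055\ldots
\end{equation}
The underlying Yang--Baxter structure was found in \cite{dGN}.

The derivation of \eqref{eq:sigma} assumes that a particular solution of the Bethe equations gives the largest eigenvalue, and that its two families of roots condense on two complex arcs with common endpoints. Statements of this kind have been proved for the six-vertex model with real roots \cite{YY,Koz,DKKMT}, and recently for square ice with roots on a complex contour \cite{BO}. These works involve a single family of roots. As far as we know, \eqref{eq:sigma} has remained without proof.

In this paper we prove \eqref{eq:sigma}. We apply the CBA to a one-parameter family of transfer matrices, with a cluster analysis resembling that of \cite{CFR}, and locate the roots only near a free-fermion point of this family. There the Bethe equations become boundary conditions for positive Toeplitz determinants. The resulting boundary value problem obeys a maximum principle, which controls both its continuation to the tiling model and its thermodynamic limit. Continuation from a free point goes back to Yang and Yang \cite{YY}. The link between Perron--Frobenius vectors and positive Toeplitz minors is due to Rietsch \cite{Rie}, in the setting of quantum cohomology.

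Section \ref{sec:GS} defines the model and states the main theorem. Section \ref{sec:CBA} contains the Bethe ansatz and the finite-size formula. The thermodynamic limit at arbitrary densities is taken in section \ref{sec:TL}. In section \ref{sec:sol} we solve the limiting problem at the twelvefold point and finish the proof.

\section{General settings\label{sec:GS}}

\subsection{Tilings and transfer matrix}

We consider edge-to-edge tilings by unit squares and unit equilateral triangles, with edge directions that are multiples of $30^\circ$. Label an edge $0$ if its direction is a multiple of $60^\circ$, and $1$ otherwise. Turn all edges labelled $1$ counterclockwise by $30^\circ$. The squares become rhombi, whose short diagonals we label $2$, and the vertices become those of the triangular lattice.

In this standard way \cite{Wid,Pur}, tilings correspond to labellings of the edges of the triangular lattice. The left, right and bottom labels of each upward triangle form a triple in
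\begin{equation}
\cP=\{(0,0,0),\ (1,1,1),\ (1,0,2),\ (2,1,0),\ (0,2,1)\},
\end{equation}
and each downward triangle is the image of such a triangle under a half-turn. The first two triples are triangular tiles. The last three are halves of squares, in the three possible orientations.

In the twelvefold phase all orientations of a tile are equally frequent, and there are $4/\sqrt3$ triangles per square \cite{OH}. The five triples then have frequencies
\begin{equation}\label{eq:freq}
2-\sqrt3,\quad 2-\sqrt3,\quad \mu_*,\quad \mu_*,\quad \mu_*,\qquad\text{where }\ \mu_*=\tfrac2{\sqrt3}-1 .
\end{equation}
Take the torus with periods $(L,0)$ and $K(-\frac12,\frac{\sqrt3}2)$, which has $LK$ vertices. Let $Z_\eps(L,K)$ be the number of its labellings whose five frequencies are within $\eps$ of \eqref{eq:freq}.

A horizontal line carries a word $w\in\{0,1,2\}^{\mathbb Z/L}$. For $t>0$, the transfer matrix is
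\begin{equation}
T(w,w')=\sum t^{\#\{i\,:\ l_i=2\}},
\end{equation}
where the sum runs over the words $l,r$ such that $(l_i,r_i,w_i)\in\cP$ and $(l_i,r_{i-1},w'_i)\in\cP$ for all $i$. At $t=1$, the trace of $T^K$ counts the labellings of the torus.

\subsection{Moves and symmetries\label{sec:sym}}

We regard $0$ and $1$ as particles and $2$ as a vacancy. A vacancy has $(l_i,r_i)=(1,0)$, a zero has $(0,0)$ or $(2,1)$, and a one has $(1,1)$ or $(0,2)$. The downward triangles impose two rules. A zero has $(2,1)$ exactly when $r_{i-1}=1$, and a one has $(0,2)$ exactly when $l_{i+1}=0$. Apart from these rules, they only exclude $(l_i,r_{i-1})=(0,1)$.

Suppose that $w$ has a vacancy, and call \emph{block} a maximal subword $1^p0^n$ with $p,n\ge1$. By the rules above, each one advances by one site and each zero stays in place, except that every block makes one of the following moves.
\begin{itemize}
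\item \textbf{Move A.} The last one of the block jumps over the $n$ zeros, to the site just after the block. The weight is $t^n$.
\item \textbf{Move B.} The first zero of the block jumps over the $p$ ones, to the first site of the block. The weight is $1$.
\end{itemize}
All choices are allowed, except A for a block and B for a block that follows it immediately. In that case two particles would land on the same site.

The numbers $a$, $c$, $m$ of zeros, ones and vacancies are thus conserved, with $a+c+m=L$. We always assume $a,c,m\ge1$, and write $\Lambda_{a,c,m}(t)$ for the spectral radius of $T$ in this sector. We shall use two symmetries.
\begin{itemize}
\item \textbf{Half-turn.} With $(Jw)_i=w_{-i}$, one has $T(w,w')=T(Jw',Jw)$.
\item \textbf{Mirror.} Reflection in a vertical line, combined with $0\leftrightarrow1$, preserves $\cP$ and exchanges $(2,1,0)$ with $(0,2,1)$.
\end{itemize}

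\subsection{Main result}

At the frequencies \eqref{eq:freq}, zeros and ones both have density $\rho=1-1/\sqrt3$, and vacancies have density $\mu_*=1-2\rho$.

\begin{thm}\label{thm:main}
Let $\sigma$ be given by \eqref{eq:sigma}.

(i) If $L\to\infty$ with $a/L\to\rho$ and $c/L\to\rho$, then $L^{-1}\log\Lambda_{a,c,m}(1)\to\sigma$.

(ii) Put $s_\eps(L)=\limsup_{K\to\infty}(LK)^{-1}\log Z_\eps(L,K)$. Then
\[
\lim_{\eps\to0}\ \liminf_{L\to\infty}s_\eps(L)=\lim_{\eps\to0}\ \limsup_{L\to\infty}s_\eps(L)=\sigma .
\]
\end{thm}

\section{Coordinate Bethe ansatz\label{sec:CBA}}

\subsection{Results}

Extend $w$ periodically to $\mathbb Z$ and choose a window of $L$ consecutive sites. Let $u_1<\dots<u_a$ be the positions of the zeros in the window, and $v_1<\dots<v_c$ those of the ones. Put
\begin{equation}\label{eq:Psi}
M(w)=\prod_{r=1}^a\xi_r^{-u_r}\prod_{s=1}^c\psi_s^{v_s}\prod_{v_s<u_r}(\xi_r+t\psi_s),\qquad \Psi(w)=\cA\,M(w),
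\end{equation}
where $\cA$ antisymmetrizes in the $\xi$'s and, separately, in the $\psi$'s.

\begin{prop}\label{prop:CBA}
Suppose that the nonzero numbers $\xi_r$, $\psi_s$ obey the Bethe equations
\begin{equation}\label{eq:BAE}
\xi_r^L=(-1)^{a-1}\prod_{s}(\xi_r+t\psi_s),\qquad \psi_s^L=(-1)^{c-1}\prod_r(\xi_r+t\psi_s).
\end{equation}
Then $\Psi$ does not depend on the window, and $T\Psi=\lambda\Psi$ with $\lambda=\prod_s\psi_s$.
\end{prop}
Up to notation, these are the equations of Widom \cite{Wid}. We give a proof that covers clusters of every size.

To describe the largest eigenvalue, consider the hook
\[
\cH=\{(i,j)\in\mathbb Z^2:\ 0\le i\le a+m,\ \ 0\le j\le c+m,\ \ i\le a\text{ or }j\le c\}.
\]
Its outer boundary $\partial\cH$ consists of the points with $i\in\{0,a+m\}$ or $j\in\{0,c+m\}$. Set $D_{i,j}=0$ outside $\cH$, and impose the $Q$-system
\begin{equation}\label{eq:Q}
D_{i,j}^2=D_{i-1,j}D_{i+1,j}+D_{i,j-1}D_{i,j+1}\qquad\text{on }\cH\setminus\partial\cH,
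\end{equation}
with the boundary values
\begin{equation}\label{eq:bc}
D_{0,j}=D_{i,0}=D_{a+m,j}=1,\qquad D_{i,c+m}=t^{mi}.
\end{equation}

\begin{prop}\label{prop:Q}
For every $t>0$, the system \eqref{eq:Q}, \eqref{eq:bc} has a unique solution that is positive on $\cH$, and
\begin{equation}\label{eq:exact}
\Lambda_{a,c,m}(t)^m=D_{a,c}.
\end{equation}
\end{prop}

\begin{rmk}\rm
At $t=1$, formula \eqref{eq:exact} gives $\Lambda_{1,1,1}=\sqrt2$ and $\Lambda_{2,2,1}=2$. Both values can be checked by hand from the moves. Bilinear relations such as \eqref{eq:Q} are classical in integrable models, see the review \cite{KNS}.
\end{rmk}

\subsection{Proofs}

\subsubsection{Configurations leading to the Bethe equations}

Shift the window by one site to the right. If its first site holds a zero, this zero becomes the last one in the window. After relabelling, its plane wave acquires the factor $(-1)^{a-1}\xi^{-L}\prod_s(\xi+t\psi_s)$. If the first site holds a one, the pair factors $\prod_r(\xi_r+t\psi)$ are replaced by $(-1)^{c-1}\psi^L$. By \eqref{eq:BAE}, $\Psi$ is unchanged in both cases.

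\subsubsection{Configurations leading to the eigenvalue and to constraints}

Choose a window that ends with a vacancy, so that no particle leaves it during a move. For a block $1^p0^n$, temporarily number its variables $\psi_1,\dots,\psi_p$ and $\xi_1,\dots,\xi_n$, and put
\[
g_A=\frac{(t\psi_p)^n}{\prod_{r=1}^n(\xi_r+t\psi_p)},\qquad g_B=\frac{\xi_1^{\,p}}{\prod_{s=1}^p(\xi_1+t\psi_s)} .
\]
To each choice $\kappa$ of moves for the blocks, allowed or not, associate
\[
M_\kappa=\lambda\,M(w)\prod_{\rm blocks}g_{\kappa(\rm block)} .
\]
This is a Laurent polynomial. If $\kappa$ is allowed and leads to $w'$, then $M_\kappa$ is $M(w')$ times the weight of the moves. It therefore suffices to prove that $\sum_\kappa\cA M_\kappa=\lambda\Psi(w)$, and that $\cA M_\kappa=0$ when $\kappa$ is forbidden.

\medskip
$\bullet$ \textbf{Collision of two particles.} For the block $10$ one has $g_A+g_B=1$. This condition is what fixes the pair factor in \eqref{eq:Psi}.

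\medskip
$\bullet$ \textbf{Block of arbitrary size.} Up to a factor symmetric in the variables of the block, $M(w)$ equals $\psi_1^0\psi_2^1\cdots\psi_p^{p-1}\,\xi_1^{n-1}\cdots\xi_n^0$. Antisymmetrize inside the block and expand the Vandermonde determinants. Inserting $g_A$ multiplies the result by the sum of the residues of
\[
\frac{z^{p+n-1}}{\prod_{s=1}^p(z-t\psi_s)\prod_{r=1}^n(z+\xi_r)}
\]
at the points $t\psi_s$. Inserting $g_B$ multiplies it by the sum of the residues at the points $-\xi_r$. All the residues add up to $1$. Doing this in each block gives $\sum_\kappa\cA M_\kappa=\lambda\Psi(w)$.

\medskip
$\bullet$ \textbf{Doubly occupied site.} Let a block ending at site $e$ choose A, and let the block starting at $e+1$ choose B. Return to the global numbering, and let $\psi_s$ and $\xi_r$ belong to the two jumping particles, which both land at $e+1$. The zero $\xi_{r-1}$ sits at $e$ and the one $\psi_{s+1}$ sits at $e+2$.

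The factor $\xi_r+t\psi_s$ is still present in $M_\kappa$. We split it into its two terms. In the first term, $\xi_{r-1}$ and $\xi_r$ both have exponent $-e$, and both are paired with exactly $\psi_1,\dots,\psi_{s-1}$. In the second, $\psi_s$ and $\psi_{s+1}$ both have exponent $e+2$, and both are paired with exactly $\xi_{r+1},\dots,\xi_a$. Each term is invariant under a transposition, so $\cA M_\kappa=0$. This proves proposition \ref{prop:CBA}.

\subsubsection{Maximum principle}

For a real function $F$ on $\cH$, let $\delta_1F$ and $\delta_2F$ be its centred second differences in $i$ and $j$. We set them to $-\infty$ when a neighbour is missing. At each point of $\cH\setminus\partial\cH$ at least one of them is finite. With $F=\log D$, equation \eqref{eq:Q} reads
\begin{equation}\label{eq:F}
e^{\delta_1F}+e^{\delta_2F}=1 .
\end{equation}
We call $F$ a subsolution if the left side is $\ge1$ on $\cH\setminus\partial\cH$, and a supersolution if it is $\le1$.

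\begin{lem}\label{lem:max}
If $F$ is a subsolution, $G$ is a supersolution and $F\le G$ on $\partial\cH$, then $F\le G$ on $\cH$. The system \eqref{eq:Q}, \eqref{eq:bc} has a unique positive solution, which is real analytic in $t>0$.
\end{lem}
\emph{Proof.} At a positive maximum of $F-G$ we have $\delta_kF\le\delta_kG$ for $k=1,2$. Equality must hold in every direction where these are finite. The maximum is then also attained at the left or at the lower neighbour. Repeating this we reach $\partial\cH$, a contradiction. Uniqueness follows.

For existence, start from the function equal to the data on $\partial\cH$ and to their minimum elsewhere. Repeatedly replace each $D_{i,j}$, for $(i,j)\in\cH\setminus\partial\cH$, by the square root of the right side of \eqref{eq:Q}. This gives an increasing sequence of subsolutions. Their logarithms are bounded by the supersolution $C-i^2-j^2$ with $C$ large, so the sequence converges to a solution.

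The linearization of \eqref{eq:F} is $e^{\delta_1F}\delta_1f+e^{\delta_2F}\delta_2f=0$, where a term with a missing neighbour is omitted. By the argument above, its only solution vanishing on $\partial\cH$ is zero. Analyticity follows from the implicit function theorem. \hfill$\square$

\subsubsection{The largest eigenvalue}

$\bullet$ \textbf{The free point.} At $t=0$, the equations \eqref{eq:BAE} have the solution
\[
\xi_r=\exp\frac{\pi i(2r-a-1)}{L-c},\qquad \psi_s=\exp\frac{\pi i(2s-c-1)}{L}.
\]
Their Jacobian there is triangular and invertible. The solution thus extends analytically to small real $t$, with distinct roots in each family. By uniqueness, complex conjugation reverses the order of each family, so $\Psi$ is real up to a constant phase.

At $t=0$, in the window $1,\dots,L$, put $\tilde u_r=u_r-\#\{s:v_s<u_r\}\in\{1,\dots,L-c\}$. Then $\Psi$ is a product of two determinants, equal to a nonzero constant times
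\[
\prod_{r<r'}\sin\frac{\pi(\tilde u_{r'}-\tilde u_r)}{L-c}\ \prod_{s<s'}\sin\frac{\pi(v_{s'}-v_s)}{L}>0 .
\]
For small $t>0$, a multiple of $\Psi$ is therefore a strictly positive right eigenvector of $T$. By the half-turn symmetry, $T$ also has a strictly positive left eigenvector. It follows that $T$ is a direct sum of irreducible matrices, each with Perron root $\lambda$. This decomposition does not depend on $t>0$.

Multiplying the equations \eqref{eq:BAE} gives $(\prod\xi_r)^L=(\prod\psi_s)^L$. Both products equal $1$ at $t=0$, so $\prod\xi_r=\lambda$.

\medskip
$\bullet$ \textbf{Toeplitz determinants.} Keep $t>0$ small. Put $x_r=t/\xi_r$, $y_s=1/\psi_s$ and
\[
h(z)=\sum_jh_jz^j=\frac{\prod_s(1+y_sz)}{\prod_r(1-x_rz)},\qquad e(z)=\sum_ie_iz^i=\frac1{h(-z)} .
\]
Define $D_{i,j}=\det(h_{j+l-k})_{k,l\le i}=\det(e_{i+l-k})_{k,l\le j}$. This is the supersymmetric Schur function of the rectangle $(j^i)$, and $D_{0,j}=D_{i,0}=1$. The Desnanot--Jacobi identity gives the relation in \eqref{eq:Q} for all $i,j\ge1$. We use the following standard facts \cite{BR,Mac}:
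\begin{gather}
D_{i,j}=\sum_{\nu}s_\nu(x)\,s_{(i^j)/\nu'}(y),\label{eq:exp}\\
D_{i,j}=0\ \text{ if }i>a\text{ and }j>c,\qquad D_{a+l,c}=D_{a,c}\Big(\prod_sy_s\Big)^l\ \text{ for }l\ge0.\label{eq:fact}
\end{gather}

The first Bethe equations say that the polynomial
\[
\prod_s(1+y_sz)+(-1)^a\,t^{L-c}z^L/\lambda
\]
vanishes at the points $z=1/x_r$. It is thus divisible by $\prod_r(1-x_rz)$, whose leading coefficient is $(-t)^a/\lambda$. The quotient has degree $c+m$ and leading coefficient $t^m$, and it agrees with $h(z)$ modulo $z^L$. Hence
\[
h_{c+m}=t^m,\qquad h_j=0\quad\text{for }c+m<j<L .
\]
In the same way, the second Bethe equations say that $\prod_r(1+x_rz)+(-1)^cz^L/\lambda$ is divisible by $\prod_s(1-y_sz)$. Hence $e_{a+m}=1$ and $e_i=0$ for $a+m<i<L$.

The determinants $D_{i,c+m}$ for $i\le a$, and $D_{a+m,j}$ for $j\le c$, are therefore triangular, and \eqref{eq:bc} holds. Finally, \eqref{eq:fact} with $l=m$ gives $D_{a,c}=\lambda^m$.

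\medskip
$\bullet$ \textbf{Positivity.} The $D_{i,j}$ are real. For $(i,j)\in\cH$, the term of lowest order in $t$ in \eqref{eq:exp} is
\[
s_{(i^j)}(y)\quad\text{if }j\le c,\qquad\qquad t^{\,i(j-c)}\,s_{((j-c)^i)}(1/\xi)\,\Big(\prod_sy_s\Big)^i\quad\text{if }j>c .
\]
At the roots of the free point, Weyl's formula writes these Schur functions as products of ratios of sines. All the angles lie in $(0,\pi)$, because $i\le L-c$ in the first case and $j-c\le(L-c)-a$ in the second. So $D$ is the positive solution of lemma \ref{lem:max} when $t$ is small.

\medskip
$\bullet$ \textbf{Continuation.} We have shown that, for small $t>0$, the Perron root of each irreducible summand of $T$ equals $D_{a,c}^{1/m}$. Both are real analytic in $t>0$, the first because it is a simple eigenvalue and the second by lemma \ref{lem:max}. They therefore agree for all $t>0$. This proves proposition \ref{prop:Q}, and shows that $\Lambda_{a,c,m}$ is analytic in $t$.

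\section{Thermodynamic limit\label{sec:TL}}

\subsection{Results}

From now on $t=1$, unless stated otherwise. We move the origin to the inner corner $(a,c)$ of the hook. Given positive densities with $\rho_0+\rho_1+\mu=1$, let
\[
\Omega=\big((-\rho_0,\mu)\times(-\rho_1,\mu)\big)\setminus\{x\ge0,\ y\ge0\}.
\]
This polygon has two \emph{inner} sides, which meet at the origin, and four \emph{outer} sides. Let $\cS$ be the set of smooth functions $g\ge0$, defined near $\overline\Omega$, that satisfy
\begin{equation}\label{eq:super}
e^{g_{xx}}+e^{g_{yy}}\le1 .
\end{equation}

\begin{prop}\label{prop:limit}
If $L\to\infty$ with $(a,c,m)/L\to(\rho_0,\rho_1,\mu)$, then
\begin{equation}\label{eq:var}
\lim\frac1L\log\Lambda_{a,c,m}(1)=\frac1\mu\,\inf_{g\in\cS}g(0,0).
\end{equation}
\end{prop}
The proof follows the usual pattern for monotone difference schemes \cite{BS}, and is simplified by the convexity of \eqref{eq:super}.

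\subsection{Proofs}

Let $F=\log D$, so that $F(0,0)=m\log\Lambda_{a,c,m}(1)$ and $F=0$ on $\partial\cH$. By lemma \ref{lem:max}, $0\le F\le2L^2-i^2-j^2$.

\medskip
$\bullet$ \textbf{Upper bound.} Let $g\in\cS$ and $\eps>0$. On a compact neighbourhood of $\overline\Omega$, the function $(1+\eps)g$ satisfies \eqref{eq:super} strictly. For large $L$, the function $(1+\eps)L^2g(i/L,j/L)$ is thus a nonnegative supersolution on $\cH$. Lemma \ref{lem:max} gives $\limsup F(0,0)/L^2\le g(0,0)$.

\medskip
$\bullet$ \textbf{Lower bound.} Take a subsequence along which $F(0,0)/L^2$ tends to its lower limit $k$. By \eqref{eq:F}, $F$ is concave along horizontal and vertical lines. The bounded functions $F(L\,\cdot)/L^2$ are therefore uniformly Lipschitz on compact subsets of $\Omega$. Along a further subsequence they converge locally uniformly to some $f\ge0$.

Use concavity and $F\ge0$, first on the row $j=0$ and then on a column. For $i,j>0$ this gives $F(-i,-j)\le(1+i/m)(1+j/m)F(0,0)$, so
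\begin{equation}\label{eq:corner}
f(-x,-y)\le(1+x/\mu)(1+y/\mu)\,k\qquad(x,y>0).
\end{equation}

Let $f_\delta$ be the convolution of $f$ with a smooth probability density supported in the disc of radius $\delta$. By Jensen's inequality, the corresponding lattice averages of $F$ satisfy \eqref{eq:F} with $\le$. Their second differences converge to the second derivatives of $f_\delta$. Hence $f_\delta$ satisfies \eqref{eq:super} at distance more than $\delta$ from $\partial\Omega$.

Let $\cD_\eps$ be the homothety of ratio $1-\eps$ centred at $(-\rho_0/2,-\rho_1/2)$. It maps $\overline\Omega$ into $\Omega$. For small $\delta$, the function $(1-\eps)^{-2}f_\delta\circ\cD_\eps$ thus belongs to $\cS$. Let $\delta\to0$, apply \eqref{eq:corner}, and let $\eps\to0$. We get $\inf_{\cS}g(0,0)\le k$, which proves proposition \ref{prop:limit}.

\section{Solution at the twelvefold point\label{sec:sol}}

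In this section $\rho_0=\rho_1=\rho$ and $\mu=\mu_*$.

\begin{prop}\label{prop:phi}
There is a function $\vph\in C^1(\overline\Omega)$, smooth in $\Omega$, such that
\begin{equation}\label{eq:PDE}
e^{\vph_{xx}}+e^{\vph_{yy}}=1\quad\text{in }\Omega .
\end{equation}
It vanishes on the outer sides, is affine on each inner side, and satisfies $\vph(0,0)=\sigma\mu_*$.
\end{prop}
We construct $\vph$ by a hodograph transformation, on a triple cover of the disc. The choice of this cover was suggested by the monodromy of finite order in Kalugin's solution \cite{Kal}.

\subsection{Two closed forms}

For $0\le u\le1$, consider the positive functions
\[
f_1(u)={}_2F_1(\tfrac12,\tfrac56;2;1-u),\qquad f_2(u)={}_2F_1(\tfrac12,\tfrac76;2;1-u).
\]
They are continuous on $[0,1]$ and equal $1$ at $u=1$. Near $u=0$ they are convergent series in $u^{1/3}$. Combine the relation $(1+2v\partial_v)\,{}_2F_1(\frac12,b;2;v)={}_2F_1(\frac32,b;2;v)$ with Euler's transformation. This gives
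\begin{equation}\label{eq:ode}
2(1-u)f_1'=f_1-u^{-1/3}f_2,\qquad 2(1-u)f_2'=f_2-u^{-2/3}f_1 .
\end{equation}
Consequently
\[
\frac{d}{du}\Big[(1-u)\big(f_1^2-u^{1/3}f_2^2\big)\Big]=-\tfrac13(1-u)\,u^{-2/3}f_2^2<0 .
\]
The bracket vanishes at $u=1$, so $f_1>u^{1/6}f_2$ for $u<1$.

For $\zeta$ in the unit disc, put $z=\zeta^3$, $u=|z|^2$ and
\[
\eta=\frac{f_1(u)+\zeta f_2(u)}{4\sqrt3}\,d\zeta,\qquad E_1=-\frac{|1-z|}{1-z},\qquad E_2=i\,\frac{|1+z|}{1+z}.
\]
The form $\eta$ is smooth and bounded in the open disc. It vanishes nowhere there, since $|\zeta|=u^{1/6}$.

\begin{lem}\label{lem:closed}
The forms $\re(E_1\eta)$ and $\re(E_2\eta)$ are closed.
\end{lem}
\emph{Proof.} Away from $\zeta=0$, the form $\eta$ is a real multiple of $q\,dz$, where $q=\zeta^{-2}f_1+\zeta^{-1}f_2$. The equations \eqref{eq:ode} give $2(1-u)\,\partial_{\bar z}q=zq-\bar q$. We also have
\[
\partial_{\bar z}\log E_1=-\frac1{2(1-\bar z)},\qquad \partial_{\bar z}\log E_2=\frac1{2(1+\bar z)} .
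\]
Therefore
\[
(1-u)\,\partial_{\bar z}(E_1q)=\frac{\re[(1-z)q]}{|1-z|},\qquad (1-u)\,\partial_{\bar z}(E_2q)=-\frac{\im[(1+z)q]}{|1+z|}.
\]
Both are real, which is the condition for closedness. \hfill$\square$

\subsection{The map onto the hook}

By lemma \ref{lem:closed}, we can define real functions $x$, $y$ on the disc by
\begin{equation}
dx=\re[(E_1-E_2)\eta],\qquad dy=\re[(E_1+E_2)\eta].
\end{equation}
They are Lipschitz on the closed disc. We normalize them by $(x,y)=(-\rho,-\rho)$ at $\zeta=1$.

\medskip
$\bullet$ \textbf{Interior.} Write
\[
\beta=i\,\frac{1+z}{1-z}=e^{2\tau+2i\theta},\qquad 0<\theta<\frac\pi2 .
\]
Then $E_2=e^{-2i\theta}E_1$. In terms of the nowhere vanishing form $\omega=2e^{-i\theta}E_1\eta$, we have
\begin{equation}\label{eq:omega}
dx=-\sin\theta\,\im\omega,\qquad dy=\cos\theta\,\re\omega .
\end{equation}
Hence $dx\wedge dy=\sin\theta\cos\theta\,\re\omega\wedge\im\omega>0$. So $\zeta\mapsto(x,y)$ is a local diffeomorphism that preserves orientation.

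\medskip
$\bullet$ \textbf{Boundary.} For $\zeta=e^{i\alpha}$ with $|\alpha|<\pi$, we have $\beta=-\cot\frac{3\alpha}2$. Let $S$ and $C$ be the signs of $\sin\frac{3\alpha}2$ and $\cos\frac{3\alpha}2$, and put $v=\sin\frac\alpha2$. Since $f_1(1)=f_2(1)=1$, we find
\begin{equation}\label{eq:bdry}
dx=\frac{S+C}{\sqrt3}\,dv,\qquad dy=\frac{S-C}{\sqrt3}\,dv .
\end{equation}
For $0<\alpha<\pi$, the point $(x,y)$ thus describes three sides of $\Omega$:
\[
\begin{array}{c|c|c|c|c}
v&\text{direction}&\text{length}&\text{endpoint}&\theta\\ \hline
(0,\frac12)&\text{right}&\rho+\mu_*&(\mu_*,-\rho)&\pi/2\\[.4ex]
(\frac12,\frac{\sqrt3}2)&\text{up}&\rho&(\mu_*,0)&0\\[.4ex]
(\frac{\sqrt3}2,1)&\text{left}&\mu_*&(0,0)&\pi/2
\end{array}
\]
The range $-\pi<\alpha<0$ gives the mirror image in the diagonal. The circle is therefore mapped homeomorphically onto $\partial\Omega$, with $\theta=\pi/2$ on the horizontal sides and $\theta=0$ on the vertical ones.

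Since the Jacobian is positive, the number of preimages of a point not on $\partial\Omega$ equals its winding number. This is $1$ in $\Omega$ and $0$ outside $\overline\Omega$. The map is open, so no interior point is sent to $\partial\Omega$. It is thus a diffeomorphism from the open disc onto $\Omega$, and a homeomorphism of the closures. From now on we regard $\theta$ and $\tau$ as functions on $\Omega$.

\subsection{The function $\vph$}

As $\beta$ is holomorphic in $\zeta$, we have $(d\tau+i\,d\theta)\wedge\omega=0$. By \eqref{eq:omega}, the real and imaginary parts of this identity are
\[
\tau_x=\cot\theta\;\theta_y,\qquad \tau_y=-\tan\theta\;\theta_x .
\]
These are the compatibility conditions of the system
\begin{equation}\label{eq:hess}
\vph_{xx}=2\log\sin\theta,\qquad \vph_{yy}=2\log\cos\theta,\qquad \vph_{xy}=\log|\beta|-\frac\sigma2 .
\end{equation}
Since $\Omega$ is simply connected, this system has a solution $\vph$, unique up to an affine function. It satisfies \eqref{eq:PDE}.

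\medskip
$\bullet$ \textbf{Regularity.} Let $d$ be the distance to $\partial\Omega$. Since $x$ and $y$ are Lipschitz, $d\le{\rm const}\,(1-|\zeta|)$. Moreover,
\[
\sin2\theta=\frac{1-|z|^2}{|1-z^2|}\ge\frac{1-|z|^2}2,\qquad \big|\log|\beta|\big|\le\log\frac2{1-|z|} .
\]
All second derivatives of $\vph$ are thus $O(1+|\log d|)$, and hence $\vph\in C^1(\overline\Omega)$.

Near an open side of $\Omega$, the tangential second derivative of $\vph$ tends to $0$ and $\vph_{xy}$ is continuous. So $\vph$ is affine on each side, and the variation of its normal derivative along the side is obtained by integrating $\vph_{xy}$. We fix $\vph$ by requiring that $\vph$ and $\nabla\vph$ vanish at $(-\rho,-\rho)$. Then $\vph=0$ on the bottom and left sides.

\medskip
$\bullet$ \textbf{Value at the inner corner.} On the circle,
\[
\log|\beta|=\log\left|\frac{\sqrt{1-v^2}\,(1-4v^2)}{v\,(3-4v^2)}\right|=\sum_bn_b\log|v-b| ,
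\]
where $n_{\pm1}=\frac12$, $n_{\pm1/2}=1$ and $n_0=n_{\pm\sqrt3/2}=-1$. As $\sum n_b=0$, a primitive is $G(v)=\sum_bn_b(v-b)\log|v-b|$. Using $(\sqrt3\pm1)^2=2(2\pm\sqrt3)$, we find
\begin{equation}
G(0)=0,\qquad G(\tfrac12)=\frac\sigma4,\qquad G(\tfrac{\sqrt3}2)=-\frac{\sqrt3\,\sigma}4,\qquad G(1)=\frac\sigma2 .
\end{equation}
Integrating \eqref{eq:hess} along the bottom side gives
\[
\vph_y(\mu_*,-\rho)=\frac2{\sqrt3}\Big(G(\tfrac12)-G(0)-\frac\sigma4\Big)=0 .
\]
Hence $\vph=0$ on the right side. The same computation along the left side shows that $\vph=0$ on the top side.

In particular $\vph_y(\mu_*,0)=0$. Integrating along the inner horizontal side gives
\[
\vph_y(0,0)=-\frac2{\sqrt3}\Big(G(1)-G(\tfrac{\sqrt3}2)-\frac\sigma2\big(1-\tfrac{\sqrt3}2\big)\Big)=-\sigma .
\]
On the inner vertical side, $\vph$ is therefore affine with slope $-\sigma$, and it vanishes at $y=\mu_*$. So $\vph(0,0)=\sigma\mu_*$, which proves proposition \ref{prop:phi}.

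\subsection{Proof of theorem \ref{thm:main}}

$\bullet$ \textbf{The eigenvalue.} By proposition \ref{prop:limit}, part (i) amounts to $\inf_\cS g(0,0)=\vph(0,0)$.

The function $\vph$ is nonnegative on $\partial\Omega$ and concave along horizontal segments, so $\vph\ge0$. Hence $(1-\eps)^{-2}\vph\circ\cD_\eps\in\cS$. Letting $\eps\to0$ shows that the infimum is at most $\vph(0,0)$.

Conversely, let $g\in\cS$ and $0<\eps<1$, and note that $g_{xx}<0$ and $g_{yy}<0$. Suppose that $\chi=(1-\eps)\vph-g$ has a positive maximum on $\overline\Omega$. We exclude each possible location.
\begin{itemize}
\item On the outer sides, $\chi\le0$.
\item At an interior maximum we would have
\[
e^{g_{xx}}+e^{g_{yy}}\ge e^{(1-\eps)\vph_{xx}}+e^{(1-\eps)\vph_{yy}}>1,
\]
contradicting \eqref{eq:super}.
\item Along an inner side $\chi$ is strictly convex, so it has no maximum between the endpoints.
\item At the origin, the $C^1$ function $\chi(\cdot,0)$ on $[-\rho,\mu_*]$ would have zero derivative. Being strictly convex on $[0,\mu_*]$, it would then increase to the right of $0$.
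\end{itemize}
Thus $g\ge(1-\eps)\vph$ for every $\eps$, and (i) follows.

\medskip
$\bullet$ \textbf{Upper bound on the number of tilings.} For small $\eps$, a labelling counted by $Z_\eps$ lies in a sector where $a/L$ and $c/L$ are within $2\eps$ of $\rho$. So $Z_\eps(L,K)\le3^L\max\Lambda_{a,c,m}(1)^K$, with the maximum taken over these sectors. Part (i) holds along every sequence of sectors, so $\lim_\eps\limsup_Ls_\eps(L)\le\sigma$.

\medskip
$\bullet$ \textbf{Lower bound on the number of tilings.} Fix $L$ and take $a=c=\lfloor\rho L\rfloor$. Let $K\to\infty$ through multiples of $L$ and of the periods of the irreducible summands of $T$. In this sector,
\[
K^{-1}\log{\rm tr}\,T(t)^K\to\log\Lambda_{a,a,m}(t)\qquad\text{for all }t>0 .
\]
Choose a labelling of the torus uniformly in the sector, and let $N_A$, $N_B$ count its triples $(2,1,0)$ and $(0,2,1)$. Since $\Lambda_{a,a,m}$ is differentiable at $t=1$, Chernoff's bound shows that $N_A/K$ converges in probability to a constant. The mirror symmetry preserves both the torus and the sector, so $N_B/K$ has the same limit.

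Over the $K$ rows, the ones advance in total by $aK+N_A$ sites and the zeros go back by $N_B$ sites. The total number of crossings between a one and a zero is $N_A+N_B$. For a given pair of particles, the number of crossings differs by at most $1$ from their relative displacement divided by $L$. Summing over the pairs,
\[
\Big|N_A+N_B-\frac aL\,(aK+N_A+N_B)\Big|\le a^2 .
\]
Both $N_A/LK$ and $N_B/LK$ therefore tend in probability to $a^2/(2L(L-a))$. As $L\to\infty$, this tends to $\rho^2/(2(1-\rho))=\mu_*$.

The other three frequencies are $a/L-N_A/LK$, $a/L-N_B/LK$ and $m/L$. So all five approach \eqref{eq:freq}. For fixed $\eps$ and large $L$, almost all labellings in the sector are thus counted by $Z_\eps$, and $s_\eps(L)\ge L^{-1}\log\Lambda_{a,a,m}(1)$. With (i), this proves (ii). \hfill$\square$

\section{Conclusion}

We have proved the Widom--Kalugin formula for the entropy of twelvefold square-triangle tilings, with the height of the torus sent to infinity first, as in the transfer matrix method. The proof also gives the exact formula \eqref{eq:exact} for the largest eigenvalue, and the variational formula \eqref{eq:var} at all positive densities.

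We have not proved that the twelvefold sector dominates all the others. By proposition \ref{prop:limit}, this is now a question about the maximum of \eqref{eq:var} over the shape of the hook. It would also be natural to extract the phason elastic constants from \eqref{eq:var}, and to look for similar positive systems in the octagonal and decagonal tilings of de Gier and Nienhuis \cite{dGN8,dGN10}.

\end{document}
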